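\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{A short proof of the limit theorem for a stationarity test in multivariate locally stationary processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the main theorem of Puchstein and Preu\ss{} (2013), which provides the null limit and the consistency of a Kolmogorov-Smirnov type statistic for testing stationarity. The statistic sums periodograms of initial segments of the sample, each over its own Fourier frequencies. One geometric sum shows that all these Riemann sums can be replaced by integrals simultaneously. What remains is a family of Gaussian quadratic forms, which is controlled by two matrix norms and Kolmogorov's tightness criterion. The argument is carried out in arbitrary dimension, works under weaker assumptions, and also yields the limiting process under fixed alternatives.
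\end{abstract}

AMS subject classification: 62M10, 62M15, 62G10, 60F17

Keywords and phrases: locally stationary processes, test for stationarity, integrated periodogram, Gaussian quadratic forms, Toeplitz matrices

\section{Introduction}

Most classical methods of time series analysis presuppose that the autocovariances of the data do not change over time. The locally stationary processes of \cite{dahlhaus1997} offer a framework in which this hypothesis can be tested, and many nonparametric tests are available [see \cite{vonsachs2000}, \cite{paparoditis2009} or \cite{dette2011}, for example]. Tests of Kolmogorov-Smirnov type, based on the pre-periodogram or on local periodograms, were studied by \cite{dahlhaus2009} and \cite{pvd2013} [see \cite{dahlpolo2009} for the underlying empirical process theory]. \cite{pp2013} proposed a multivariate statistic of this type which needs no window length. It uses the ordinary periodogram of the first $n$ out of $T$ observations, summed over the frequencies $2\pi k/n$, for all even $n\le T$. Their main result, Theorem 3.1, establishes weak convergence of the resulting two-parameter process under the null hypothesis and describes the size of each of its entries under the alternative.

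The difficulty of that theorem lies in the fact that the frequency grid moves with $n$. The original proof, which is the only one we know of, computes the covariances between periodograms on different grids by splitting the pairs of frequencies according to their distance. It bounds the higher cumulants by sums over indecomposable partitions, using estimates of \cite{eichler2008} and \cite{pv2013}. It then passes increment bounds of all orders to the entropy argument of \cite{dahlhaus1988}. The calculations are written out for univariate series and, apart from the mean, under the null hypothesis.

The goal of this paper is to show that these calculations can be avoided. The sum over Fourier frequencies and the corresponding integral are both quadratic forms in the data, and the $(s,t)$ entries of their matrices differ by at most $C/(n-|s-t|)$. This inequality controls the mean and the fluctuation of the difference so well that a union bound removes all grids at once. Two different grids are therefore never compared. For the integrals, the operator norm gives asymptotic normality, the Frobenius norm gives tightness, and the covariance follows by dominated convergence. Beyond standard facts on Fourier series, Gaussian vectors and weak convergence, we quote only Kolmogorov's tightness criterion.

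The ingredients have a long history. Functional limit theorems for the integrated periodogram of a stationary Gaussian series are due to \cite{ibragimov1963} and \cite{malevic1964}, and versions for initial segments of the sample appear in the change-point work of \cite{picard1985} and \cite{giraitis1992}. Treating such statistics through the eigenvalues of a quadratic form is classical [see \cite{grenander1958} and \cite{avram1988}, or \cite{benhariz2026} for a recent use of the same two norms]. So is the passage between sums and integrals for one fixed weight function [cf.\ Section 5.10 in \cite{brillinger1981}]. Closest to our matrix estimate is Theorem 1 of \cite{karnik2019}, who compare the same two matrices for a symmetric frequency band and show that the difference has numerical rank of order $\log n$. Our contribution is to apply such a comparison to all $n$ and all frequency ranges simultaneously, which brings the theorem within reach of the classical method.

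Section 2 describes the model. Section 3 states the theorem together with a more general result from which it follows, and the appendix in Section 4 contains the complete proofs.

\section{The set up}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm of a matrix, and $\vee$ and $\wedge$ for maximum and minimum. The observations $\bs X_{1,T},\dots,\bs X_{T,T}$ take values in $\R^d$ and satisfy the following conditions.

\begin{assumption}\label{ass}
We have $\bs X_{t,T}=\sum_{l=0}^\infty\bs\Psi_{t,T,l}\bs Z_{t-l}$, where the $\bs Z_t$ are independent standard normal vectors in $\R^d$ and $\bs\Psi_{t,T,l}\in\R^{d\times d}$. There are functions $\bs\Psi_l:[0,1]\to\R^{d\times d}$ and numbers $\psi_l\ge0$ with $\sum_{l=0}^\infty\psi_l<\infty$ such that
\begin{itemize}
\item[i)] $\displaystyle\sum_{l=0}^\infty\max_{1\le t\le T}\|\bs\Psi_{t,T,l}-\bs\Psi_l(t/T)\|=O(1/T)$,
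\item[ii)] $\|\bs\Psi_l(u)\|\le\psi_l$ and $\|\bs\Psi_l(u)-\bs\Psi_l(u')\|\le\psi_l|u-u'|$ for all $l\ge0$ and $u,u'\in[0,1]$.
\end{itemize}
\end{assumption}

Assumption 2.1 of \cite{pp2013} implies this with $\psi_l=\sup_u\|\bs\Psi_l(u)\|+\sup_u\|\bs\Psi_l'(u)\|$. It additionally requires $\sum_l l\psi_l<\infty$ and summable second derivatives, neither of which is needed here. The local autocovariances and the time-varying spectral density matrix are
\[
\bs\Gamma(u,h):=\sum_{\substack{l,m\ge0\\ l-m=h}}\bs\Psi_l(u)\bs\Psi_m(u)^\top,\qquad
\bs f(u,\lambda):=\frac1{2\pi}\sum_{h\in\Z}\bs\Gamma(u,h)e^{-i\lambda h}.
\]
The function $\bs f$ is bounded and its entries satisfy $f_{ab}(u,\lambda)=f_{ba}(u,-\lambda)$. The hypothesis to be tested is
\begin{equation}\label{null}
\text{H}_0:\quad \bs f(u,\lambda)=\bs f(\lambda)\ \text{ does not depend on }u.
\end{equation}
For $(v,\omega)\in[0,1]^2$ put
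\[
\bs F(v,\omega):=\frac1{2\pi}\int_0^{\omega\pi}\!\!\int_0^v\bs f(u,\lambda)\,du\,d\lambda,\qquad
\bs D(v,\omega):=v\big(\bs F(v,\omega)-v\bs F(1,\omega)\big).
\]
The function $\bs D$ vanishes under \eqref{null} and serves as the measure of non-stationarity.

\section{Testing for stationarity}

\subsection{The test statistic}

For $1\le n\le T$ let $\lambda_{k,n}=2\pi k/n$ and
\[
\bs I_n(\lambda):=\frac1{2\pi n}\sum_{s,t=1}^n\bs X_{s,T}\bs X_{t,T}^\top e^{-i\lambda(s-t)},\qquad
\hat{\bs F}_T(n,\omega):=\frac1T\sum_{k=1}^{\lfloor\omega n/2\rfloor}\bs I_n(\lambda_{k,n}),
\]
and set $\hat{\bs F}_T(0,\omega):=0$. The test of \cite{pp2013} is based on the suprema of the absolute entries of
\begin{equation}\label{stat}
\hat{\bs D}_T(v,\omega):=v\Big(\hat{\bs F}_T\big(2\lfloor vT/2\rfloor,\omega\big)-v\hat{\bs F}_T(T,\omega)\Big).
\end{equation}
[In their displayed definition the first periodogram carries the index $2\lfloor T/2\rfloor$. This is a misprint for $2\lfloor vT/2\rfloor$, the index used in their text and proofs.]

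The symbol $\Rightarrow$ stands for weak convergence in the space of bounded matrix valued functions on $[0,1]^2$ with the supremum norm. For complex random variables, $\Cov(Y,Y')=\E[(Y-\E Y)(Y'-\E Y')]$ is taken without conjugation. The matrices $\hat{\bs D}_T(v,\omega)$ and the processes approximating them are Hermitian, so the covariances of their entries determine those of all real and imaginary parts. The following result is Theorem 3.1 of \cite{pp2013}, under our weaker assumption.

\begin{theorem}\label{main}
Under Assumption \ref{ass} the following statements hold.
\begin{itemize}
\item[a)] Under \eqref{null} we have $\sqrt T\hat{\bs D}_T\Rightarrow\bs G$, where $\bs G$ is a centered Gaussian process with
\begin{align*}
&\Cov\big([\bs G(v,\omega)]_{a,b},[\bs G(v',\omega')]_{a',b'}\big)\\
&\qquad=\frac{vv'(v\wedge v'-vv')}{2\pi}\int_0^{(\omega\wedge\omega')\pi}f_{ab'}(\lambda)f_{ba'}(-\lambda)\,d\lambda .
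\end{align*}
\item[b)] There is a constant $C_0>0$ such that, for every $(a,b)\in\{1,\dots,d\}^2$,
\begin{align*}
\mathbb P\Big(\sup_{v,\omega}|[\hat{\bs D}_T(v,\omega)]_{a,b}|>C_0\Big)\to1
&\quad\text{if}\quad\sup_{v,\omega}|[\bs D(v,\omega)]_{a,b}|>0,\\
\sup_{v,\omega}|[\hat{\bs D}_T(v,\omega)]_{a,b}|=O_P(T^{-1/2})
&\quad\text{if}\quad\sup_{v,\omega}|[\bs D(v,\omega)]_{a,b}|=0.
\end{align*}
\end{itemize}
\end{theorem}

\subsection{Approximation by the integrated periodogram}

Let $\X$ be the $d\times T$ matrix with columns $\bs X_{t,T}$. To a complex $T\times T$ matrix $A$ we associate the quadratic form
\[
\bs Q(A):=\frac1{2\pi T}\,\X A\X^\top=\frac1{2\pi T}\sum_{s,t=1}^TA(s,t)\bs X_{s,T}\bs X_{t,T}^\top .
\]
For $n\ge1$ we then have $\hat{\bs F}_T(n,\omega)=\bs Q(P_{n,K})$ with $K=\lfloor\omega n/2\rfloor$ and
\[
P_{n,K}(s,t):=1\{s\vee t\le n\}\,\frac1n\sum_{k=1}^Ke^{-i\lambda_{k,n}(s-t)} .
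\]
We now replace the sum by an integral and interpolate the indicator linearly. That is, we define $A_{v,\omega}(s,t):=g_v(s\vee t)\,c_\omega(s-t)$, where
\[
g_v(r):=1\wedge\big((vT-r+1)\vee0\big),\qquad
c_\omega(h):=\frac1{2\pi}\int_0^{\omega\pi}e^{-i\lambda h}\,d\lambda .
\]
Thus $\bs Q(A_{n/T,\omega})=\frac n{2\pi T}\int_0^{\omega\pi}\bs I_n(\lambda)\,d\lambda$, and $A_{v,\omega}$ is affine in $v$ between consecutive multiples of $1/T$. The process
\[
\bs U_T(v,\omega):=\sqrt T\big(\bs Q(A_{v,\omega})-\E\bs Q(A_{v,\omega})\big)
\]
is Hermitian, has continuous paths and vanishes for $v=0$.

\begin{theorem}\label{general}
Under Assumption \ref{ass} the following statements hold, whether or not \eqref{null} is true.
\begin{itemize}
\item[a)] $\bs U_T\Rightarrow\bs U$, where $\bs U$ is a centered Gaussian process with continuous paths and
\begin{equation}\label{kernel}
\Cov\big([\bs U(v,\omega)]_{a,b},[\bs U(v',\omega')]_{a',b'}\big)
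=\frac1{2\pi}\int_0^{v\wedge v'}\!\!\int_0^{(\omega\wedge\omega')\pi}\!\!f_{ab'}(u,\lambda)f_{a'b}(u,\lambda)\,d\lambda\,du .
\end{equation}
\item[b)] Uniformly over $(v,\omega)\in[0,1]^2$ and integers $n\ge0$ with $0\le vT-n\le2$,
\[
\sqrt T\big(\hat{\bs F}_T(n,\omega)-\bs F(v,\omega)\big)=\bs U_T(v,\omega)+o_P(1).
\]
\end{itemize}
\end{theorem}

\begin{rem}
{\rm Theorem \ref{general} contains more than Theorem \ref{main}. It gives the limit of $\sqrt T(\hat{\bs D}_T-\bs D)$ under fixed alternatives [see \eqref{alt} below]. Moreover, part b) is uniform down to $v=0$, so the outer factor $v$ in \eqref{stat} is not needed for weak convergence.}
\end{rem}

\begin{rem}
{\rm The hypothesis \eqref{null} does not force the functions $\bs\Psi_l$ to be constant, as the example $\bs\Psi_l(u)=\bs\Psi_l(0)\bs O(u)$ with orthogonal matrices $\bs O(u)$ shows. The original covariance calculation takes them to be constant, whereas the proof below needs no such restriction. The bootstrap theorem of \cite{pp2013} is a separate result and is not considered here.}
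\end{rem}

\section{Appendix}

\subsection{Proof of Theorem \ref{main}}

Apply Theorem \ref{general} b) once with $n=2\lfloor vT/2\rfloor$ and once with $v=1$, $n=T$. By Theorem \ref{general} a) and the continuous mapping theorem,
\begin{equation}\label{alt}
\sqrt T(\hat{\bs D}_T-\bs D)\Rightarrow\bs G,\qquad
\bs G(v,\omega):=v\big(\bs U(v,\omega)-v\bs U(1,\omega)\big).
\end{equation}

\noindent\textbf{Proof of part a):} Under \eqref{null} we have $\bs D=0$, and the integration over $u$ in \eqref{kernel} only produces the factor $v\wedge v'$. In the covariance of $\bs G$ this factor becomes $vv'(v\wedge v'-vv')$ by bilinearity. Since $f_{a'b}(\lambda)=f_{ba'}(-\lambda)$, this is the stated kernel.

\medskip\noindent\textbf{Proof of part b):} By \eqref{alt}, $\sup_{v,\omega}\|\hat{\bs D}_T(v,\omega)-\bs D(v,\omega)\|=O_P(T^{-1/2})$. Both assertions follow if $C_0$ is half the smallest positive number among the $d^2$ values $\sup_{v,\omega}|[\bs D(v,\omega)]_{a,b}|$, with $C_0=1$ if all of them vanish. \hfill$\Box$

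\subsection{Proof of Theorem \ref{general}}

The letter $C$ denotes constants which depend only on the model, and $|y-y'|:=|v-v'|+|\omega-\omega'|$ for $y=(v,\omega)$ and $y'=(v',\omega')$. The $c_\omega(h)$ are the Fourier coefficients of the indicator of $[0,\omega\pi]$, and the $c_\omega(-h)$ are those of the indicator of $[-\omega\pi,0]$. Parseval's identity therefore gives $\sum_h|c_\omega(h)|^2=\omega/2$ and, for $m\in\Z$,
\begin{equation}\label{parseval}
\sum_{h\in\Z}c_\omega(h)c_{\omega'}(m-h)=c_{\omega\wedge\omega'}(m),\qquad
\sum_{h\in\Z}c_\omega(h)c_{\omega'}(h-m)=0 .
\end{equation}
We also have
\begin{equation}\label{op}
\|P_{n,K}\|\le1,\qquad\|A_{v,\omega}\|\le1 .
\end{equation}
Indeed, $P_{n,K}$ is an orthogonal projection. The Hermitian matrix $A_{n/T,\omega}$ satisfies $0\le z^*A_{n/T,\omega}z=\frac1{2\pi}\int_0^{\omega\pi}|\sum_{t\le n}z_te^{i\lambda t}|^2d\lambda\le z^*z$, and $A_{v,\omega}$ is a convex combination of two such matrices. We begin with two preparatory steps.

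\medskip\noindent\textit{The covariances of the data.} Let $\tilde\X$ have columns $\sum_l\bs\Psi_l(t/T)\bs Z_{t-l}$, and define $\tilde{\bs Q}$ from $\tilde\X$. Assumption \ref{ass} gives $\E\|\tilde\X\|_F^2=O(T)$ and $\E\|\X-\tilde\X\|_F^2=\sum_{t,l}\|\bs\Psi_{t,T,l}-\bs\Psi_l(t/T)\|_F^2=O(1/T)$. Hence, by the Cauchy-Schwarz inequality,
\[
\E\sup_{\|A\|\le1}\|\bs Q(A)-\tilde{\bs Q}(A)\|
\le\frac1{2\pi T}\E\Big[\|\X-\tilde\X\|_F\big(\|\X\|_F+\|\tilde\X\|_F\big)\Big]=O(1/T).
\]
In view of \eqref{op} we may assume from now on that $\X=\tilde\X$. Then
\[
\bs\Sigma(s,t):=\E\bs X_{s,T}\bs X_{t,T}^\top=\sum_{l-m=s-t}\bs\Psi_l(s/T)\bs\Psi_m(t/T)^\top .
\]
With the summable sequence $\rho(h):=\sum_{l-m=h}\psi_l\psi_m$ we obtain $\|\bs\Gamma(u,h)\|\le\rho(h)$ and
\begin{equation}\label{cov}
\|\bs\Sigma(s,t)\|\le\rho(s-t),\qquad
\|\bs\Sigma(s,t)-\bs\Gamma(u,s-t)\|\le\rho(s-t)\Big(\Big|\frac sT-u\Big|+\Big|\frac tT-u\Big|\Big).
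\end{equation}

\medskip\noindent\textit{Gaussian quadratic forms.} Stack the observations into one vector $\xi\in\R^{dT}$. Its covariance matrix $S$ is symmetric with absolute row sums at most $d\sum_h\rho(h)$, so $\|S\|\le C$. For a real matrix $M$, the variable $\xi^\top M\xi$ is distributed as $\sum_j\mu_j\eta_j^2$, where the $\eta_j$ are independent standard normal and the $\mu_j$ are the eigenvalues of $\frac12S^{1/2}(M+M^\top)S^{1/2}$. Here $\max_j|\mu_j|\le C\|M\|$ and $\sum_j\mu_j^2\le C\|M\|_F^2$. The cumulants $\kappa_q=2^{q-1}(q-1)!\sum_j\mu_j^q$ of $\xi^\top M\xi$ thus satisfy
\begin{equation}\label{cum}
|\kappa_q|\le C_q\|M\|^{q-2}\|M\|_F^2\le C_q\|M\|_F^q\qquad(q\ge2).
\end{equation}
We have $[\bs Q(A)]_{a,b}=(2\pi T)^{-1}\xi^\top(A\otimes e_ae_b^\top)\xi$, with $e_a$ the $a$th unit vector. The real and imaginary parts of this entry are therefore of the form $\xi^\top M\xi$ with $\|M\|\le\|A\|/T$ and $\|M\|_F\le\|A\|_F/T$. Since the sixth central moment equals $\kappa_6+15\kappa_4\kappa_2+10\kappa_3^2+15\kappa_2^3$, it follows that
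\begin{equation}\label{six}
\E\|\bs Q(A)-\E\bs Q(A)\|^6\le CT^{-6}\|A\|_F^6 .
\end{equation}

\medskip\noindent\textbf{Proof of part a):} It is enough to verify two claims.
\begin{itemize}
\item[(1)] \textit{[Tightness]} The sequence $\bs U_T$ is tight in the space of continuous functions on $[0,1]^2$.
\item[(2)] \textit{[Finite dimensional distributions]} These converge to centered Gaussian laws with covariances \eqref{kernel}.
\end{itemize}

\noindent\textit{Proof of (1):} We use Kolmogorov's criterion [Corollary 16.9 in \cite{kallenberg2002}]: continuous processes $Y_T$ on $[0,1]^2$ with values in a Euclidean space and $Y_T(0,0)=0$ form a tight sequence if $\E\|Y_T(y)-Y_T(y')\|^p\le C|y-y'|^{2+\varepsilon}$ for all $T,y,y'$ and some fixed $p,\varepsilon,C>0$.

The map $(s,t)\mapsto(s\vee t,s-t)$ is injective, so a matrix with entries $g(s\vee t)c(s-t)$ has Frobenius norm at most $\|g\|_{\ell^2}\|c\|_{\ell^2}$. The numbers $g_v(r)\in[0,1]$, $1\le r\le T$, increase with $v$ and have sum $vT$, whence $\|g_v\|_{\ell^2}^2\le T$ and $\|g_v-g_{v'}\|_{\ell^2}^2\le T|v-v'|$. By Parseval's identity, $\|c_\omega-c_{\omega'}\|_{\ell^2}^2=|\omega-\omega'|/2$. Changing one parameter at a time we get $\|A_y-A_{y'}\|_F^2\le T|y-y'|$, and \eqref{six} yields
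\[
\E\|\bs U_T(y)-\bs U_T(y')\|^6\le C|y-y'|^3 .
\]

\noindent\textit{Proof of (2):} Fix a real linear combination of real and imaginary parts of entries of $\bs U_T$ at finitely many points. By \eqref{op} it equals $\xi^\top M\xi-\E\xi^\top M\xi$ with $\|M\|=O(T^{-1/2})$, and so $\|M\|_F\le\sqrt{dT}\|M\|=O(1)$. By \eqref{cum} its cumulants of order $q\ge3$ tend to zero. By the method of moments and the Cram\'er-Wold device, it remains to show that the covariances of $\bs U_T$ converge to \eqref{kernel}.

The formula for Gaussian fourth moments shows that $\Cov([\bs U_T(v,\omega)]_{a,b},[\bs U_T(v',\omega')]_{a',b'})$ equals
\[
\frac1{4\pi^2T}\sum_{s,t,s',t'=1}^TA_{v,\omega}(s,t)A_{v',\omega'}(s',t')
\big[\Sigma_{ab'}(s,t')\Sigma_{a'b}(s',t)+\Sigma_{aa'}(s,s')\Sigma_{b'b}(t',t)\big].
\]
Call the contributions of the two products $V_{T,1}$ and $V_{T,2}$. With $s=t+h$, $s'=t+k$ and $t'=t+h-j$ we have
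\[
V_{T,1}=\frac1{4\pi^2}\sum_{h,j,k\in\Z}c_\omega(h)c_{\omega'}(j+k-h)
\Big\{\frac1T\sum_tg_v(s\vee t)g_{v'}(s'\vee t')\Sigma_{ab'}(s,t')\Sigma_{a'b}(s',t)\Big\},
\]
where the inner sum runs over those $t$ for which all four indices lie in $\{1,\dots,T\}$. For fixed $h,j,k$ the four indices are within bounded distance of each other. Apart from $O(1)$ terms, the weights $g$ thus merely restrict the sum to $1\le t\le(v\wedge v')T$, and by \eqref{cov} the two covariances equal $\Gamma_{ab'}(t/T,j)$ and $\Gamma_{a'b}(t/T,k)$ up to $O(1/T)$. So the expression in braces tends to $\int_0^{v\wedge v'}\Gamma_{ab'}(u,j)\Gamma_{a'b}(u,k)\,du$. It is bounded by $\rho(j)\rho(k)$, and $\sum_h|c_\omega(h)c_{\omega'}(j+k-h)|\le1/2$ by the Cauchy-Schwarz inequality. Dominated convergence and the first identity in \eqref{parseval} give
\[
V_{T,1}\to\frac1{4\pi^2}\int_0^{v\wedge v'}\sum_{j,k\in\Z}c_{\omega\wedge\omega'}(j+k)\Gamma_{ab'}(u,j)\Gamma_{a'b}(u,k)\,du .
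\]
By the definitions of $c_{\omega\wedge\omega'}$ and $\bs f$, this is the right-hand side of \eqref{kernel}. After exchanging $(s',a')$ with $(t',b')$, the term $V_{T,2}$ has the same form as $V_{T,1}$, but with $c_{\omega'}(h-j-k)$ in place of $c_{\omega'}(j+k-h)$. The second identity in \eqref{parseval} then gives $V_{T,2}\to0$.

\medskip\noindent\textbf{Proof of part b):} We show the following two claims, uniformly over $1\le n\le T$, integers $0\le K\le n/2$ and $\omega\in[0,1]$, and then account for the rounding of $v$ and $\omega$.
\begin{itemize}
\item[(3)] \textit{[Sums and integrals]} $\bs Q(P_{n,K})=\bs Q(A_{n/T,2K/n})+o_P(T^{-1/2})$.
\item[(4)] \textit{[Bias]} $\E\bs Q(A_{n/T,\omega})=\bs F(n/T,\omega)+O(1/T)$.
\end{itemize}

\noindent\textit{Proof of (3):} The matrix $R_{n,K}:=P_{n,K}-A_{n/T,2K/n}$ vanishes on the diagonal and for $s\vee t>n$. For the other entries put $h=s-t$ and $x=2\pi h/n$, so that $0<|x|<2\pi$. Evaluating the geometric sum and the integral gives
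\[
R_{n,K}(s,t)=\frac{1-e^{-iKx}}n\Big(\frac1{e^{ix}-1}-\frac1{ix}\Big).
\]
On $[-2\pi,2\pi]$ the only singularities of the function in parentheses are a removable one at $0$ and simple poles at $\pm2\pi$. Its modulus is therefore at most $C/(2\pi-|x|)$, and
\[
|R_{n,K}(s,t)|\le\frac C{n-|h|}.
\]
Exactly $n-|h|$ pairs $(s,t)\in\{1,\dots,n\}^2$ have difference $h$. Together with \eqref{cov} this shows
\[
\|\E\bs Q(R_{n,K})\|\le\frac CT\sum_{|h|<n}\rho(h)\le\frac CT,\qquad
\|R_{n,K}\|_F^2\le\sum_{|h|<n}\frac C{n-|h|}\le C\log(2T).
\]
By \eqref{six} we get $\E\|\sqrt T\bs Q(R_{n,K})\|^6\le CT^{-3}\log^3(2T)$. There are at most $T^2$ pairs $(n,K)$, so
\[
\E\max_{n,K}\|\sqrt T\bs Q(R_{n,K})\|^6\le\frac{C\log^3(2T)}T\to0 .
\]

\noindent\textit{Proof of (4):} Since $\bs F(v,\omega)=\frac1{2\pi}\sum_hc_\omega(h)\int_0^v\bs\Gamma(u,h)\,du$, the difference $\E\bs Q(A_{n/T,\omega})-\bs F(n/T,\omega)$ equals
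\[
\frac1{2\pi}\sum_{h\in\Z}c_\omega(h)\sum_{t=1}^n\int_{(t-1)/T}^{t/T}\Big(1\{1\le t+h\le n\}\bs\Sigma(t+h,t)-\bs\Gamma(u,h)\Big)du .
\]
The indicator vanishes for at most $|h|$ values of $t$, each of which contributes at most $\rho(h)/T$ in norm. For the other $t$, \eqref{cov} bounds the integrand by $(|h|+2)\rho(h)/T$. Hence the sum over $t$ has norm at most $2(1+|h|)\rho(h)/T$. Because $|c_\omega(0)|\le1/2$ and $|c_\omega(h)|\le1/(\pi|h|)$ for $h\ne0$, we have $(1+|h|)|c_\omega(h)|\le1$. Claim (4) now follows from the summability of $\rho$.

\medskip\noindent\textit{Rounding:} Let $y=(v,\omega)$ and $0\le vT-n\le2$. Put $K=\lfloor\omega n/2\rfloor$ and $y'=(n/T,2K/n)$, or $y'=(0,0)$ if $n=0$. By (3) and (4), uniformly in $y$ and $n$,
\[
\sqrt T\big(\hat{\bs F}_T(n,\omega)-\bs F(y')\big)=\bs U_T(y')+o_P(1)
\]
[for $n=0$ all terms vanish]. It remains to replace $y'$ by $y$. The rectangles spanned by the origin and these two points differ by a set of area at most $4/T$, so $\bs F(y)-\bs F(y')=O(1/T)$. If $n\ge\sqrt T$, then $|y-y'|\le4/\sqrt T$. Otherwise both points lie within distance $4/\sqrt T$ of the edge $v=0$, on which $\bs U_T$ vanishes. In either case
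\[
\|\bs U_T(y)-\bs U_T(y')\|\le2\sup_{|z-z'|\le4/\sqrt T}\|\bs U_T(z)-\bs U_T(z')\|,
\]
and the right-hand side is $o_P(1)$ by the tightness shown in (1). \hfill$\Box$

\end{document}
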